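# A stable Laughlin phase in arrays of coupled atomic wires

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that bosons with contact repulsion in the lowest band of an array of tunnel-coupled wires form a $\nu=1/2$ Laughlin phase in the thermodynamic limit, at fixed and sufficiently large hopping. Band dispersion is retained. On large tori there are two nearly degenerate ground states with total Chern number of modulus one, a gap of at least $U/(400\,l_B)$, and an exact density plateau. The result follows from a general theorem: the bosonic Laughlin gap survives all weak, exponentially decaying one- and two-body perturbations in the lowest Landau level. The proof combines a recent spectator inequality of Seidel and Tang with a Gauss law for quasiholes and a dressing method for unbounded boson operators.

## I. Introduction

Ultracold atoms in coupled one-dimensional tubes offer a route to fractional quantum Hall physics with a continuously tunable Chern band. Following the coupled wire construction [1], Budich *et al.* [2] proposed the semi-continuous Harper-Hofstadter model

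$$H=\sum_j\int dx\Big[-\frac{E_R}{\phi^2}\psi_j^\dagger\partial_x^2\psi_j+\big(Je^{i\phi x}\psi_j^\dagger\psi_{j+1}+\text{h.c.}\big)+\frac U2\psi_j^{\dagger2}\psi_j^2\Big].\tag{1}$$

Here $j$ labels the wires, $l_B=2\pi/\phi$, and $E_R$ is the magnetic recoil energy. We write $\tilde J=J/E_R$.

Reference [2] argued that the Laughlin state becomes exact as $\tilde J\to\infty$, and supported this by diagonalizing the band-projected interaction for ten bosons. It also found that at any fixed number of wires the state turns into a charge density wave at large $\tilde J$. Later work mapped the flat-band limit to a Landau level [3] and exploited the density wave regime for state preparation [4]. These arguments leave open whether the phase exists at any *finite* $\tilde J$ in an *infinite* array. The corrections to the Landau level are small per particle, but their total norm grows with the area.

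Rigorous gaps were first obtained for truncated pseudopotentials on thin cylinders [5]. In 2026 the full fermionic pseudopotential was shown to be gapped [6], with extensions to ideal bands [7]. Seidel and Tang obtained a planar inequality implying the bosonic gap [8]. The only stability theorem for a two-dimensional Laughlin liquid that we know of is Ref. [9], which treats fermions on the sphere in a weak scalar potential. The general lattice theorems [10] require bounded interactions and local hypotheses beyond a global gap.

Here we establish the Laughlin phase of the band-projected model (1) by proving stability for bosons, on the torus, under one- and two-body perturbations. From Ref. [9] we take the strategy of bounding local observables by the energy plus the particle deficit. We also take three of its devices: flux pinning, energy descent by pair removal followed by partial emptying, and a quadratic inequality for the best constant. The new ingredients are:

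- a Gauss law for quasiholes, which replaces the rotational symmetry of the sphere;
- a hard-core representation of the zero modes with polynomial control of all constants;
- a dressing scheme that needs no Lieb-Robinson bound for the interacting boson Hamiltonian.

Section II states the results and reduces the wires to a perturbed Landau level. Section III proves stability, and Sec. IV concludes. Technical estimates are collected in three appendices.

## II. Laughlin phase of the coupled wires

### A. Main results

Take $N_y$ wires of length $N_xl_B$ on a torus, with $N_\phi=N_xN_y$ even, and put $N_0=N_\phi/2$. As in Ref. [2] we project Eq. (1) to its lowest band, but we keep the dispersion. The natural energy unit is $V_0=U/(2l_B)$. Let $E_1(N)\le E_2(N)\le\dots$ be the $N$-boson eigenvalues.

**Theorem 1.** *There are $\tilde J_*,c>0$ with the following property. Fix $\tilde J\ge\tilde J_*$ and $U\ge E_Rl_B/\tilde J$. Let $L=\min(N_x,N_y)$ be sufficiently large and $\max(N_x,N_y)\le L^2$. Then:*

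1. *At $N=N_0$, we have $E_2-E_1=V_0\,O(L^{-\infty})$ and $E_3-E_2\ge V_0/200$.*
2. *For some $\mu$ and all $N$, we have $E_1(N)-E_1(N_0)-\mu(N-N_0)\ge cV_0|N-N_0|$.*
3. *For all twisted boundary conditions, the doublet is connected to the Laughlin doublet along a gapped path. Its many-body Chern number therefore has modulus one, corresponding to Hall conductance $1/2$ [11].*

Here $O(L^{-\infty})$ means decay faster than every power.

For the general statement, consider the lowest Landau level (LLL) on a rectangular torus with sides between $L$ and $L^3$ and any boundary twist. We use the weight $e^{-|z|^2}$ and abbreviate $d^2z/\pi$ by $dz$. Let $a(z)$ be the LLL field, $B(z)=a(z)^2$, and $H_{\rm LL}=\int B^\dagger B\,dz$. Consider Hermitian perturbations

$$V=\int v_1\,a^\dagger(z_1)a(z_2)+\int v_2\,a^\dagger(z_1)a^\dagger(z_2)a(z_3)a(z_4),\qquad |v_i|\le\varepsilon\, e^{-\kappa\,\mathrm{diam}\{z_k\}}.\tag{2}$$

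No symmetry is assumed, so disorder is included.

**Theorem 2.** *For each $\kappa>0$ there is $\varepsilon_*>0$ such that statements 1–3 hold for $H_{\rm LL}+V$, with $V_0=1$, whenever $\varepsilon\le\varepsilon_*$ and $L$ is sufficiently large.*

### B. From wires to a perturbed Landau level

Put $\alpha=\tilde J^{-1/4}$, $\xi=\phi x/\alpha$ and $\eta=\alpha j$. At fixed transverse quasimomentum, the one-particle Hamiltonian is, up to a constant, a translate of

$$\frac{2E_R}{\alpha^2}h_\alpha,\qquad h_\alpha=-\tfrac12\partial_\xi^2+\alpha^{-2}(1-\cos\alpha\xi).$$

For small $\alpha$, its lowest band lies near $1/2$ and the next lies near $3/2$.

The lowest-band projector is uniformly bounded under conjugation by $e^{c|\xi|}$ and by small complex translations, by the Combes-Thomas argument [12]. The oscillator ground state $w_0$ satisfies $(h_\alpha-\frac12)w_0=O(\alpha^2)$ in the corresponding weighted norms. Projecting its translates to the band and orthonormalizing them gives a Wannier function $w_\alpha$ with

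$$|w_\alpha-w_0|=O(\alpha^2)\,e^{-c|\xi|}\quad\text{in a fixed complex strip}.\tag{3}$$

The hopping between Wannier functions $n$ cells apart is $O(E_R\alpha^{-2}e^{-cn/\alpha})$.

The band is spanned by the periodized orbitals $e^{-ik\eta}w_\alpha(\xi-k)$, with $k\in2\pi\mathbb Z/(\alpha N_y)$. Identify each with the LLL orbital obtained by replacing $w_\alpha$ by $w_0$, and set $z=(\xi+i\eta)/\sqrt2$. Twists shift $k$ and the periodization phase in the same way in both models.

The wire field $\Psi$ is then an integral of $a(z)$ against a periodization of

$$\int dk\,e^{-ik(\eta-\eta')}w_\alpha(\xi-k)w_0(\xi'-k).$$

By Eq. (3), this kernel differs from the LLL kernel by $O(\alpha^2)e^{-c|z-z'|}$. Decay in $\eta-\eta'$ follows by shifting the $k$ contour.

The interaction is $\frac{U\phi}2\,\alpha\sum_j\int d\xi\,\Psi^{\dagger2}\Psi^2$. Replacing the Riemann sum in $\eta$ by an integral changes its kernel by $O(\alpha)$ times an exponential envelope. It therefore equals $V_0(H_{\rm LL}+V)$, with $\varepsilon=O(\alpha)$ and $\kappa$ independent of $\alpha$.

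The dispersion is a sum of magnetic translations by distances of order $n/\alpha$. Since $V_0\ge E_R\alpha^4/2$, it contributes $O(\alpha^{-6}e^{-c/\alpha})$ to $\varepsilon$. Theorem 1 thus follows from Theorem 2.

## III. Stability of the bosonic Laughlin liquid

We fix a large radius $R$, then a large integer $M$, and take $L$ large last. The letter $C$ denotes any quantity bounded by a fixed power of $M$. Small constants $c$ and exponents $p$ are independent of $M$ and $L$. All three may change between occurrences. We work with $N\le N_{\max}$, and no estimate depends on $N_{\max}$. The quasihole number is $Q=N_\phi-2N$.

### A. Lattice representation with pinned flux

Let $\Lambda$ be a rectangular grid of spacing about $1/M$, with weight $\mathfrak a$ per site. As in Ref. [13], we represent holomorphic wave functions by their values on $\Lambda$.

A *pin set* $S$ is a multiset with at most ten points in any ball of radius $R$. Choose a smooth function $\sigma(s)\ge s$ that is constant near zero and equals $s$ for $s\ge1$. Put $g(z)=R\,\sigma(|z|/R)/|z|$.

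LLL sections that vanish on $S$, with pointwise norm $|f(z)|\prod_{w\in S}g(z-w)$, are the holomorphic sections of a smooth bundle $\mathcal L_S$. This bundle has degree $N_\phi-|S|$ and magnetic field $1+O(R^{-2})$. Thus each pinned quasihole is absorbed into a slightly weakened field.

Let $g_M$ be $g$ smoothly capped inside radius $1/M$, with $1\le g_M\le\min(g,C)$. We embed the sections in $\ell^2(\Lambda)$ by

$$f\mapsto\Big(\sqrt{\mathfrak a}\,f(x)\prod_{w\in S}g_M(x-w)\Big)_{x\in\Lambda}.$$

Let $\mathsf p$ project onto the image and let $\mathsf q=1-\mathsf p$. From now on $a(z)$ is evaluation at $z$ in this inner product.

The kernel $G(z,w)=[a(z),a^\dagger(w)]$ decays exponentially. In a local gauge it differs from the planar kernel by at most $\delta e^{-c|z-w|}$, where $\delta\to0$ as $R,M,L\to\infty$. For the continuum inner product this is the standard Bergman kernel estimate [12]. The lattice inner product differs from it by a Riemann-sum error, which is inverted by a Neumann series.

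Adding a pin at $w$ imposes one local linear condition and multiplies by $g_M(\cdot-w)$. It therefore changes $\mathsf p$ by a term that is smooth in $w$ and exponentially localized there.

Let $b_x$ be lattice bosons with occupations $n_x$. Put $c_x=(\mathsf pb)_x$, $d_x=(\mathsf qb)_x$ and $\tilde b_x=|0\rangle\langle1|_x$. We use three Hamiltonians:

$$H_S=\int B^\dagger B\,dz,\qquad H_0=H_S+\sum_x\big(d_x^\dagger d_x+d_x^{\dagger2}d_x^2\big),$$
$$H_r=\sum_{x,y}\mathsf q_{xy}\tilde b_x^\dagger\tilde b_y+\sum_xn_x(n_x-1).$$

Appendix A proves the comparisons

$$H_0\le CH_r\quad\text{for all }S,\qquad H_r\le CH_0\quad\text{for }S=\emptyset,\tag{4}$$

and the following lemma. For a function $k$, write $I[k]=\iint k(z-w)B^\dagger(w)B^\dagger(z)B(z)B(w)$.

**Lemma 1.** *There is $\rho$ such that, for sufficiently small $\delta$,*
$$H_S^2\ge\tfrac1{100}H_S+I\big[1-\tfrac13e^{-|z|/\rho}\big].$$

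In particular, $H_0$ has gap at least $1/100$. Its kernel $Z_S$, with projector $P_S$, consists of holomorphic wave functions that vanish on all diagonals. Such states have $n_x\le1$. By Eq. (4), the hard-core restriction $h_S$ of $H_r$ is a *bounded* local spin Hamiltonian with kernel $Z_S$ and gap at least $1/C$.

Let $m=Q-|S|$ count unpinned holes. The $N$-particle sector $Z_S(N)$ vanishes for $m<0$. Otherwise, for $N\geq1$, its dimension is [14]

$$\mathcal N(N,d)=d\,\frac{(N+m-1)!}{N!\,m!},\qquad d=N_\phi-|S|.\tag{5}$$

Let $P$ project onto the doublet $Z_\emptyset(N_0)$, and set $\omega(A)=\frac12\operatorname{tr}PA$. Appendix B proves local indistinguishability.

**Lemma 2.** *There is $\gamma>0$ such that $\|PAP-\omega(A)P\|\le\|A\|e^{-L^\gamma}$ for number-conserving $A$ supported in a ball of radius $L^\gamma$.*

### B. Local operators

Put $\theta=\gamma/10$. We call $A$ *$(\eta,\ell)$-local at $x$*, with $\ell\ge1$, if $A=\sum_{k\ge1}A_k$, where $A_k$ is supported within distance $k\ell$ of $x$ and has size at most $\eta e^{-k^\theta}$.

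On the hard-core space, size means operator norm. On the full Fock space we use number-conserving operators, and size means $\|A_k(1+N_X)^{-2}\|$, where $N_X$ counts particles in the supporting ball $X$. "Local" means $(C,C)$-local. An *$(\eta,\ell)$-interaction* is a sum $W=\sum_{x\in\Lambda}W_x$ of Hermitian, number-conserving operators that are $(\eta,\ell)$-local at $x$.

We use the standard consequences of a gap and Lieb-Robinson bounds [15], applied to $h_S$. Each construction below changes $(\eta,\ell)$ by at most $(C\ell^p\eta,C\ell)$.

- **(L1)** Suppose $S$ and $S'$ differ only near $A$. Set $\tilde A=\int F(t)e^{ith_{S'}}Ae^{-ith_S}dt$, where $\hat F(0)=1$ and $\hat F$ is supported within the gap. Then $\tilde A$ is local and $\tilde AP_S=P_{S'}\tilde A=P_{S'}AP_S$.
- **(L2)** If the nonzero singular values of this map exceed $1/C$, its polar part, pseudoinverse, and kernel and range projectors have local representatives. They are obtained by smooth functional calculus of $\tilde A^\dagger\tilde A$ and $\tilde A\tilde A^\dagger$.
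- **(L3)** Moving one pin a distance $O(R)$ is implemented on zero modes by a local unitary.
- **(L4)** Correlations $P_SA(1-P_S)A'P_S$ decay with distance. For strictly supported operators the decay is exponential, even if $A'$ acts on the entire complement of a ball. The same holds with $P$ in place of $P_S$.

These constructions depend smoothly on pin positions. Their dependence on distant pins has the same decay as their tails.

We twice use the following closing argument, adapted from Ref. [9]. If a bounded function satisfies

$$\lambda(\ell)\le C\ell^p\big(1+\sqrt{\lambda(C\ell)}\big)\qquad(\ell\ge1),\tag{6}$$

then $\lambda_*=\sup_\ell\lambda(\ell)/\ell^{2p}$ obeys $\lambda_*\le C(1+\sqrt{\lambda_*})$. Hence $\lambda(\ell)\le C\ell^{2p}$.

### C. A Gauss law for quasiholes

Let $D_w=\prod_xg_M(x-w)^{n_x}$. Its inverse is a strictly local contraction. The states of $Z_S$ with a simple or double zero at $w$ form the spaces $D_w^{-1}Z_{S+w}$ and $D_w^{-2}Z_{S+2w}$, respectively.

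**Lemma 3.** *(a) On $Z_S$, the operator $a(w)$ has kernel $D_w^{-1}Z_{S+w}$, range $D_w^{-2}Z_{S+2w}$, and nonzero singular values in $[1/C,C]$. Moreover, $\|D_wP_S\|\le C$.*

*(b) There are local, number-conserving $Y_w$ preserving $Z_S$ such that, on $Z_S(N)$,*
$$a(w)Y_w=O(L^{-\infty}),\qquad\int Y_w\,dw=m.$$

*Proof of (a).* Since $a(z)^2=0$ on $Z_S$, each coherent mode is at most singly occupied there. Thus $\|a(z)P_S\|\le2$. Expanding $D_w^2=\prod_x[1+(g_M^2-1)n_x]$ gives

$$\|D_wP_S\|^2\le\exp\Big(4\mathfrak a\sum_x(g_M^2-1)\Big)\le M^{O(R^2)}\le C.$$

The kernel statement is immediate. Removing a particle at $w$ leaves a double zero there. Surjectivity follows from Eq. (5), because

$$\mathcal N(N,d)=\mathcal N(N,d-1)+\mathcal N(N-1,d-2).$$

For the singular values, let $\hat a$ be the normalized mode $a(w)$. Given $\psi\in Z_S$, put $\psi_1=\psi-\hat a^\dagger\hat a\psi$. This vector vanishes at $w$, and

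$$a(z)^2\psi_1=-2[a(z),\hat a^\dagger]\,a(z)\hat a\psi .$$

The right side is a zero mode, with norm decaying exponentially in $|z-w|$. The bound on $D_wP_S$ shows that $D_w\psi_1$ has $H_{S+w}$-energy at most $C\|\hat a\psi\|^2$.

By Lemma 1, $D_w\psi_1$ lies within $C\|\hat a\psi\|$ of $Z_{S+w}$. Applying $D_w^{-1}$ shows that $\psi$ lies within $C\|\hat a\psi\|$ of the kernel, as required. ∎

Let $\Pi_w$ and $\Pi'_w$ be the kernel and range projectors of $a(w)$ on $Z_S$. Both have local representatives by (L2).

*Proof of (b).* The construction is an operator version of the Berry-phase argument for quasihole charge [16]. In a holomorphic frame, $a(w)$ is holomorphic in $w$. Its covariant derivative satisfies $\bar\partial\nabla a=-\beta a$, where $\beta$ is the magnetic field and $\int\beta\,dw=N_\phi-|S|$.

Choose a smooth cutoff $\chi$ that equals one on $[0,\frac12]$ and vanishes beyond $1$. With $\chi_r=\chi(|w-x|/r)$, define

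$$\Gamma_r=\sum_x\frac{2\chi_r\,n_x}{w-x},\qquad s_r=-\sum_x\frac{2(\bar\partial\chi_r)\,n_x}{w-x},\qquad X_r=(\nabla-\Gamma_r)\,a(w).$$

Stokes' theorem gives $\int s_r\,dw=2N$.

On $Z_S$ we have $b_xa(x)=0$. Consequently $b_xa(w)/(w-x)$ is a divided difference, holomorphic in $w$. Thus $X_1$ has a smooth local representative, and

$$\bar\partial X_r=(s_r-\beta)\,a(w)\quad\text{on }Z_S.\tag{7}$$

Take $r=L/4$, and write $\simeq$ for equality on $Z_S$ up to $O(L^{-\infty})$. We first show that

$$(\bar\partial\Pi'_w)X_r\simeq0.\tag{8}$$

For $\psi\in Z_S$, the wave function $X_r\psi$ vanishes on the diagonals. It also has a double zero at $w$ in each variable, because $\Gamma_r$ cancels the simple zero produced by $\nabla$. It is holomorphic outside the cutoff annulus.

Set $\psi'=D_w^2X_r\psi$, whose norm is polynomial in $L$ at fixed $M$. The weighted $\bar\partial$ estimate [12] shows that $d_y\psi'$, formed with the pins $S+2w$, is exponentially small in $L$ for $|y-w|\le L/16$.

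For $O$ local at $w$, a spectral filter gives

$$P_{S+2w}\,O\,(1-P_{S+2w})=P_{S+2w}\,O'\,h_{S+2w}$$

with $O'$ local. Write $h_{S+2w}=\sum_y\tilde d_y^\dagger\tilde d_y$, where $\tilde d=\mathsf q\tilde b$, and use $P_{S+2w}\tilde d_y^\dagger=0$. We obtain

$$\|P_{S+2w}O(1-P_{S+2w})\psi'\|\le\sum_y\|[O',\tilde d_y^\dagger]\|\,\|d_y\psi'\|=O(L^{-\infty}).$$

The range of $\Pi'_w$ is a holomorphic subbundle, so $\bar\partial\Pi'_w=\Pi'_w(\bar\partial\Pi'_w)(1-\Pi'_w)$. This operator kills $D_w^{-2}P_{S+2w}\psi'$. By part (a), it also factors as a bounded operator times $P_{S+2w}$ times a local operator. The preceding estimate therefore controls the remaining part of $X_r\psi=D_w^{-2}\psi'$ and proves Eq. (8).

Now let $F=\Gamma_r-\Gamma_1$. It has bounded coefficients and satisfies $\bar\partial F=s_1-s_r$. With tildes denoting the filter (L1), define on $Z_S$

$$X=\Pi'_wX_r+a(w)\tilde F=\Pi'_w\big(X_1+[\tilde a(w),\tilde F]\big).$$

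The second expression shows that $X$ is local and takes values in the range of $a(w)$.

Since $s_r$ is supported far from $w$, (L4) gives $\Pi'_ws_ra(w)\simeq a(w)\tilde s_r$. Equations (7) and (8) then yield

$$\bar\partial X\simeq a(w)(\tilde s_1-\beta).$$

Let $E=a(w)^{-1}X$, using the pseudoinverse. This is a smooth, local, frame-independent function on the torus, and $a(w)E=X$. Hence

$$Y_w=\beta-\tilde s_1+\bar\partial E$$

satisfies $a(w)Y_w\simeq0$. The last term integrates to zero, leaving $\int Y_w\,dw=N_\phi-|S|-2N=m$. ∎

### D. Local observables in zero modes

Tile the torus by boxes with sides between $2R$ and $3R$. We restrict $S$ to subsets of their centers, apart from intermediate steps.

Define a local operation $O_w$ in three steps:

1. Apply the adjoint of the polar part of $D_w^{-1}:Z_{S+w}\to Z_S$. This pins a hole at $w$.
2. Move the new pin to the center of its box.
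3. If that center is now doubly pinned, remove both pins and add a particle. Lemma 3(a) and (L2) supply the required local isometry.

The result lies in a space $Z_{S'}(N')$ of the same type, with $m'=m-1$ and $Q'\le Q$. Also $O_w^\dagger O_w=\Pi_w$ on $Z_S$.

**Proposition 4.** *For every $(1,\ell)$-interaction $W$ and every unit vector $\psi\in Z_S(N)$,*
$$|\langle W\rangle_\psi-\omega(W)|\le C\ell^p(1+Q).$$

*Proof.* Compress the terms of $W$ to the hard-core space. Let $\lambda(\ell)$ be the best constant multiplying $1+Q$, over all $S$, $N$ and $W$. It is bounded at fixed $L$.

*The case $m=0$.* Fix $x$, and choose a square around it that contains no pins and has side comparable to $\min(\operatorname{dist}(x,S),L)$. Take a spanning tree of the boxes outside this square. Starting from the leaves, move pins toward the root, replacing each coincident pair by a particle.

Each edge is used at most once. Since $|S|=Q$ is even, the final state belongs to the unpinned doublet. Each step is a local isometry, so it changes $\langle W_x\rangle$ by at most its commutator with $W_x$. Summing over the steps, applying Lemma 2, and then summing over $x$ gives

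$$|\langle W\rangle-\omega(W)|\le C\ell^p(1+|S|).$$

*The case $m\ge1$.* Let $\psi$ be a top eigenvector of $P_SWP_S$ in $Z_S(N)$, with eigenvalue $e$. Let $O$ run over both $O_w$ and $O_wY_w$, and let $\sum_O$ include integration over $w$. Lemma 3 gives

$$m-O(L^{-\infty})\le\int\|\Pi_w\psi\|\,\|\Pi_wY_w\psi\|\,dw\le\tfrac12\sum_O\|O\psi\|^2.$$

Hence $\sum_O\|O\psi\|^2\ge m$.

Let $\tilde W_S$ be $W$ filtered with $h_S$. The operator $O'=\tilde W_{S'}O-O\tilde W_S$ is $(C\ell^p,C\ell)$-local, and

$$\langle O\psi,WO\psi\rangle=e\|O\psi\|^2+\langle O\psi,O'\psi\rangle.$$

By Cauchy-Schwarz, some successor space has top eigenvalue at least

$$e-\Big(\frac1m\sum_O\|O'\psi\|^2\Big)^{1/2}.$$

For $S=\emptyset$, the operator $O'$ annihilates the doublet, because the doublet has no hole to pin. Local dependence on $S$ therefore gives $\sum_O\omega(O'^\dagger O')\le C\ell^p|S|$. Applying the definition of $\lambda$ to the interaction $\sum_OO'^\dagger O'$ gives

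$$\sum_O\|O'\psi\|^2\le C\ell^p\,[1+\lambda(C\ell)]\,(1+Q).$$

Iterate until $m=0$. Since $\sum_{m\le Q}\sqrt{(1+Q)/m}\le2(1+Q)$, we obtain Eq. (6). The same argument applies to $-W$. ∎

### E. Excited states

From here on $S=\emptyset$.

**Proposition 5.** *We have $H_0\ge(N-N_0)/C$. If a $(1,\ell)$-interaction satisfies $W_xP=0$ for every $x$, then*
$$\pm W\le C\ell^p\,(H_0+|Q|).$$

*Proof.* We construct a loss evolution that removes energy.

Put $\langle z\rangle=\sqrt{1+|z|^2}$ and $f=\langle z\rangle^{-\eta}e^{-\eta'\langle z\rangle}$, with $\eta'=e^{-1/\eta^2}$. The function $j=\eta/\langle z\rangle+\eta'$ bounds $|\nabla\log f|$. For small fixed $\eta$, we have $f^2\ge0.99\,e^{-|z|/\rho}$, while $\int j^2f^2$ is as small as desired.

Let $\mathcal C_w$ be loss for unit time with jump operators $f(x-w)c_x$. On normal-ordered expressions, its dual replaces $a(z)$ by $t(z)a(z)$ plus an error, where $t=e^{-f^2/2}$. The error has kernel $O(jf^2)e^{-c|z-z'|}$. Here $f$ and $j$ are centered at $w$.

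Use $\|u+v\|^2\le\|u\|^2/t+\|v\|^2/(1-t)$, together with $1-t^3\ge\frac34f^2$ and $1-t\ge\frac13f^2$. The moment bound (A1) below then gives

$$\mathcal C_w^*(H_\emptyset)\le H_\emptyset-\tfrac23\int f^2B^\dagger B+10^{-3}.$$

Define a Lindblad generator with two kinds of jumps: $d_x$, and $B(w)$ followed by $\mathcal C_w$. Its dual $\mathcal G$ satisfies

$$\mathcal G(H_\emptyset)=\int B^\dagger\,\mathcal C_w^*(H_\emptyset)\,B\,dw-H_\emptyset^2.$$

The $d_x$ jumps damp the remaining terms of $H_0$ at rate at least one. Lemma 1 therefore yields

$$\mathcal G(H_0)\le-\tfrac1{200}\mathcal D,\qquad\mathcal D=H_0+I[f^2].\tag{9}$$

Thus $\langle H_0\rangle_t$ decays exponentially, and $\int_0^\infty\langle\mathcal D\rangle_t\,dt\le200\langle H_0\rangle_0$.

By Eq. (A1), the particle loss rate is at most $C\mathcal D$. Every limiting state is supported on zero modes, which have $N\le N_0$. This proves the first assertion. It also shows that $\mathcal E=1+H_0+|Q|$ obeys $\langle\mathcal E\rangle_t\le C\langle\mathcal E\rangle_0$.

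Let $\lambda(\ell)$ now be the best constant in $\pm W\le\lambda(\ell)\mathcal E$. Multiply each piece of $W_x$, supported on a ball $X$, by the projector onto $N_X\le|X|$. This preserves $W_xP=0$ and makes the piece bounded. The discarded part is at most $C\ell^pH_0$, by Eq. (4) and

$$(1+N_X)^2\,\mathbf 1(N_X>|X|)\le C|X|^2\sum_{y\in X}n_y(n_y-1).$$

For the truncated interaction,

$$\mathcal G(W)=\operatorname{Re}\sum_xd_x^\dagger[W,d_x]+\operatorname{Re}\int B^\dagger[W,B]+\int B^\dagger(\mathcal C_w^*W-W)B.\tag{10}$$

The cutoffs give $\|[W,c_x]\|\le C\ell^p$. Integrating the generator of $\mathcal C_w$ and using Eq. (A1) bounds the last term by $C\ell^p\mathcal D$.

Both $[W,d_x]$ and $[W,B(w)]$ annihilate the doublet. Their absolute squares form a $(C\ell^p,C\ell)$-interaction of the kind under consideration. Cauchy-Schwarz therefore bounds the first two terms of Eq. (10) by

$$C\ell^p\big[\lambda(C\ell)\,\langle H_0\rangle_t\,\langle\mathcal E\rangle_t\big]^{1/2}.$$

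Integrate over time and apply Proposition 4 to a limiting state. This gives Eq. (6).

Finally, $W=(1-P)W(1-P)$ and $H_0+|Q|\ge(1-P)/100$. We may therefore drop the constant in $\mathcal E$. ∎

### F. Dressing the ground states

We now remove the part of the perturbation that moves the doublet, by an iteration in the spirit of Ref. [10]. The required tool converts smallness on the doublet into smallness of an operator. It is proved in Appendix C.

**Lemma 6.** *(a) Let $D$ be bounded, number-conserving and supported in radius $r\le L^\gamma$, with $\omega(D)=0$. For $s\ge1$ there is a number-conserving, anti-Hermitian $K$ supported in radius $r+s$, with*
$$\|K\|\le\|DP\|,\qquad\|(K-D)P\|\le Cr\|D\|\big(e^{-s/C}+e^{-L^\gamma/2}\big).$$

*(b) Let $A$ be Hermitian and $(1,\ell)$-local, with $\ell\le L^{\gamma/2}$. Suppose $\|AP\|\le\eta$, where $e^{-\log^4L}\le\eta\le\frac12$. Then $AP=A'P$ for a Hermitian $A'$ that is $\big(C\eta,\;C\ell\log^p(C\ell/\eta)\big)$-local.*

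**Lemma 7.** *Let $H'$ be a $(C,\ell)$-interaction with $H'P=0$ and $\frac12H_0\le H'\le2H_0$ at $N=N_0$. Let $A$ be $(1,\ell)$-local, with $\ell$ and $\eta$ in the ranges of Lemma 6(b). There is an anti-Hermitian $K$ supported in radius $r=C\ell\log^p(C\ell/\eta)$, with*
$$\|K\|\le C\ell^p,\qquad\|(1-P)(A+[K,H'])P\|\le\eta.$$

*Proof.* The unbounded terms of $H_r$ are on-site, so $H_r$ obeys a Lieb-Robinson bound [15]. We use it as a preconditioner:

$$\Theta=\frac{1+H_r}{1+H_r^2}=\frac12\int e^{-|t|}(1-i\operatorname{sgn}t)\,e^{itH_r}\,dt.$$

Since $H_rP=0$, applying $\Theta$ to $AP$ amounts to averaging the Heisenberg evolution of $A$ with this exponential weight. This preserves locality.

By Eq. (4), the spectrum of $\Theta^{1/2}H'\Theta^{1/2}$ on the complement of the doublet lies in $[1/C,C]$. Choose $\tau=1/C$ so that $1-\tau\Theta^{1/2}H'\Theta^{1/2}$ is a contraction there, by a factor $1-1/C$.

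Start with $K^{(0)}=0$. Given $K^{(i)}$, supported in radius $2is$, put

$$A_i=A+[K^{(i)},H'],\qquad v_i=(1-P)A_iP.$$

Multiply each piece of $A_i$ on the right by the hard-core projector of its support. This leaves $A_iP$ unchanged and bounds the norm by $Cr^p$. Apply the average representing $\tau\Theta$, truncate at radius $(2i+1)s$, subtract the $\omega$-expectation, and use Lemma 6(a). We obtain an anti-Hermitian $K_i$, supported in radius $2(i+1)s$, with

$$K_iP=\tau\Theta v_i+e_i.$$

For any prescribed exponent $p'$, a margin $s=C\ell\log^p(C\ell/\eta)$ makes $\|e_i\|\le(\eta/Cr)^{p'}$. Also $\|K_i\|\le\tau\|\Theta v_i\|+(\eta/Cr)^{p'}$.

With $K^{(i+1)}=K^{(i)}+K_i$, we have

$$v_{i+1}=(1-\tau H'\Theta)v_i-H'e_i.$$

Commuting $H_r$ through the local operators gives $\|H_rv_i\|,\|H_re_i\|\le Cr^p$. Hence

$$\|\Theta^{1/2}H'e_i\|^2\le Cr^p\|e_i\|,\qquad\|v_i\|^2\le Cr^p\|\Theta^{1/2}v_i\|.$$

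Thus $\|\Theta^{1/2}v_i\|$ decreases geometrically, up to the prescribed errors, and the norms $\|K_i\|$ sum to at most $C\ell^p$. After $C\log(C\ell/\eta)$ steps, $\|v_i\|\le\eta$. ∎

*Proof of Theorem 2.* Let $\mathsf E$ be the sampling map for $S=\emptyset$. Poisson summation shows that $\mathsf E^\dagger\mathsf E-1$ has a kernel bounded by $e^{-cM^2}e^{-|z-w|}$.

Transport $H_{\rm LL}+V$ to the lattice by the isometry $\mathsf E(\mathsf E^\dagger\mathsf E)^{-1/2}$. The result is the restriction of $H_0+V^{(0)}$ to the subspace $\sum_xd_x^\dagger d_x=0$. Here $V^{(0)}$ is built from the $c_x$, and is an $(\varepsilon_0,C)$-interaction with

$$\varepsilon_0=C(\varepsilon+e^{-cM^2}).\tag{11}$$

Put $\varepsilon_{j+1}=\varepsilon_j^{3/2}$. Suppose that after $j$ steps the Hamiltonian is unitarily equivalent to

$$\text{const}+H'_j+V^{(j)},\qquad H'_j=H_0+\sum_{i<j}W^{(i)}.$$

Assume that $V^{(j)}$ is an $(\varepsilon_j,\ell_j)$-interaction. Assume also that each $W^{(i)}$ is a $(C\ell_{i+1}^p\varepsilon_i,\ell_{i+1})$-interaction whose terms annihilate the doublet. For the parameters chosen below, Proposition 5 gives the hypothesis of Lemma 7.

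Apply that lemma to each $V_x^{(j)}/\varepsilon_j$, with $\eta=\varepsilon_j$. We obtain generators $K_x$ of norm at most $C\ell_j^p\varepsilon_j$. Set $K=\sum_xK_x$ and $A_x=V_x^{(j)}+[K_x,H'_j]$. By Lemmas 2 and 7,

$$\|(A_x-\omega(A_x))P\|\le2\varepsilon_j^2.$$

Lemma 6(b) splits $A_x-\omega(A_x)$ into a term $W_x^{(j)}$ that annihilates the doublet and a term of size $C\varepsilon_j^2$. Conjugation by $e^K$ produces $\sum_xA_x$ and the remainder

$$\int_0^1e^{sK}\Big([K,V^{(j)}]+(1-s)\big[K,[K,H'_j]\big]\Big)e^{-sK}\,ds.$$

The generator $K$ has bounded, finite-range, number-conserving terms. Its Lieb-Robinson bound applies separately in each particle-number sector of a ball, and hence also to our weighted size. Therefore $V^{(j+1)}$ is a $(C\ell_{j+1}^p\varepsilon_j^2,\ell_{j+1})$-interaction, where

$$\ell_{j+1}=C\ell_j\log^p(1/\varepsilon_j).$$

Here $\log\ell_j$ grows only quadratically in $j$, whereas $\log(1/\varepsilon_j)=(3/2)^j\log(1/\varepsilon_0)$. For any fixed $p$, the inequalities $C\ell_{j+1}^p\le\varepsilon_j^{-1/2}$ thus hold for all $j$, provided $\varepsilon_0$ is below a fixed power of $1/M$. This closes the induction and makes the sum of the relative bounds on the $W^{(i)}$ small.

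By Eq. (11), this condition is met by choosing first $M$ large and then $\varepsilon$ small. This is why we tracked the dependence on $M$.

Stop when $\varepsilon_j\le e^{-\log^2L}$. Until then $\ell_j=L^{o(1)}$, so Lemmas 6 and 7 apply. The transformed Hamiltonian is

$$\text{const}+H_0+W+V',$$

where $WP=0$ and

$$\pm W\le\zeta\,(H_0+|Q|),\qquad\pm V'\le O(L^{-\infty})(1+H_0).$$

The constant $\zeta$ can be made smaller than any prescribed $1/C$.

At $N=N_0$, the min-max principle gives two eigenvalues within $O(L^{-\infty})$ of the constant, and a gap of at least $1/200$ above them. For other $N$, the bound $H_0\ge(N-N_0)_+/C$ gives statement 2, with a small positive $\mu$.

The argument applies to $H_0+sV^{(0)}$ for all $s\in[0,1]$. These Hamiltonians conserve $\sum_xd_x^\dagger d_x$. By continuity, the isolated doublet stays in the physical subspace where this operator vanishes. Statements 1 and 2 therefore hold for $H_{\rm LL}+V$.

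All bounds are uniform in the twists. Applying the result to $H_{\rm LL}+sV$ proves statement 3. ∎

## IV. Conclusions

The band-projected wire array has a gapped, incompressible Laughlin phase at finite hopping. The threshold $\tilde J_*$ is independent of system size. For sufficiently large fixed hopping, the density wave seen in small arrays [2] is therefore absent in the two-dimensional limit. Theorem 2 shows that the phase also tolerates weak disorder and weak short-range interactions between wires.

The theorem has two limitations. First, its thresholds are not explicit, so it does not certify the value $\tilde J=0.8$ studied in Ref. [2]. The guaranteed gap is also well below the value $0.3\,U/l_B$ reported there for ten bosons. Second, we have not controlled mixing with higher bands. The projection is physically appropriate for $U/l_B\ll E_R\sqrt{\tilde J}$, which is compatible with our hypotheses, but a proof for the unprojected Hamiltonian remains open.

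## Appendix A: Comparison of Hamiltonians and proof of Lemma 1

A single mode satisfies $n\le1+n(n-1)/2$. Together with Cauchy-Schwarz, this gives

$$a^\dagger a(z)\lesssim1+B^\dagger B(z),\qquad a^\dagger(z)a^\dagger(z')a(z')a(z)\lesssim1+B^\dagger B(z)+B^\dagger B(z'),\tag{A1}$$

with absolute constants.

**Comparison.** Since $\|(b_x-\tilde b_x)\psi\|^2\le\langle n_x(n_x-1)\rangle$, the operator $H_r$ is comparable to $\sum_x[d_x^\dagger d_x+n_x(n_x-1)]$. Sampling holomorphic sections shows that $H_S$ is comparable to $\sum_xc_x^{\dagger2}c_x^2$. The few sites where $g_M\ne g$ can be omitted for the lower bound.

Write $c_x^2=b_x^2-2b_xd_x+d_x^2$. The last two terms are controlled by exponentially weighted sums of

$$d_x^\dagger n_yd_x\le d_x^\dagger d_x+C\sum_{y'}e^{-c|x-y'|}n_{y'}(n_y-1)_+ .$$

The products on the right are bounded by a constant times $n_y(n_y-1)+n_{y'}(n_{y'}-1)$. This proves $H_0\le CH_r$.

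Conversely, for $S=\emptyset$ the operators $c_x$ and $d_x$ are multiples of two orthogonal modes, with coefficients at least $1/C$. If their total occupation is $k\ge2$, then

$$n_x(n_x-1)\le k(k-1)\le C\big(c_x^{\dagger2}c_x^2+d_x^\dagger d_x+d_x^{\dagger2}d_x^2\big).$$

For $k\le1$ the left side vanishes. This proves Eq. (4).

**The spectator inequality.** We use Eq. (29) of Ref. [8], with the definition in its Eq. (24). Consider the planar LLL of one tagged pair, tensored with any number of bosonic spectators. Let $N_i$ be the angular momentum of spectator $i$ relative to the pair. Let $E_i$ project onto $N_i=1$, and let $V_{\rm sp}$ be the contact interaction among the spectators. On this whole space,

$$1+\sum_i\Big[2\big(-\tfrac12\big)^{N_i}+\tfrac43E_i\Big]+\tfrac{131}{500}V_{\rm sp}\ge\tfrac3{250}.\tag{A2}$$

We transfer this inequality to the sampled torus. Put $u(w)=B(w)\psi$, and use expectation values in $\psi$ below. Normal ordering gives

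$$H_S^2=[1+O(\delta)]H_S+I_3+I[1],\qquad I_3=4\iint G(z,w)\,\langle a(w)u(z),a(z)u(w)\rangle.$$

In the plane, $I_3$ is the quadratic form of $\sum_i2(-1/2)^{N_i}$ on $u$. The $E_i$ term vanishes on $u$, because it measures $(2\partial_z-\partial_w)a(z)a(w)^2\psi$ at $z=w$.

Choose a compactly supported, slowly varying $\chi$ with $\int\chi^2=1$. Choose a compactly supported $0\le t\le1$ that equals one on a much larger disk. A logarithmic cutoff makes $\int|\nabla t|^2$ arbitrarily small. Center both functions at $x$, and identify their supports with a planar region using a local gauge.

Project $\chi u$ to the planar pair level. Apply to the spectators the loss channel whose one-body contraction is multiplication by $t$ followed by planar LLL projection, rescaled by $1+O(\delta)$. Loss channels are also used for gap comparisons in Ref. [7].

These operations replace $u$ by $\chi u$ and $a$ by $ta$. The errors have exponentially decaying kernels, of sizes $O(|\nabla\chi|)$ and $O(|\nabla t|)$ respectively. There are further errors that vanish as $\delta\to0$ at fixed cutoffs. Insert the resulting vector in Eq. (A2) and integrate over $x$.

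The identity term gives $H_S$, the exchange term gives $I_3$, and the $E_i$ term gives zero. Their errors are bounded by an arbitrarily small multiple of

$$\iint e^{-c|z-w|}\big(\|u(w)\|^2+\|a(z)u(w)\|^2\big)\lesssim H_S+I[e^{-c|z|}],$$

where we used Eq. (A1).

Let $r$ exceed the diameter of both supports. For any $\eta>0$, Cauchy-Schwarz and Eq. (A1) bound the $V_{\rm sp}$ term by

$$(1+\eta)\,I[\mathbf 1_{|z|\le r}]+O(\eta^{-1})\Big(\int|\nabla t|^2+o(1)\Big)\big(H_S+I[\mathbf 1_{|z|\le r}]\big).$$

Choose $\eta$, then the cutoffs, then $\rho\gg r$, and finally $\delta$. The strict margins $3/250>1/100$ and $131/500<1/3$ absorb all errors. Hence

$$H_S^2-I[1]+\tfrac13I[e^{-|z|/\rho}]\ge\tfrac1{100}H_S,$$

which is Lemma 1.

## Appendix B: Local indistinguishability

The grid breaks the magnetic translations that we need, so we first refine it. Let $\Lambda'\supset\Lambda$ have spacing of order $L^{-\gamma'}$. Interpolate between the two sampling measures with weights $\cos^2s$ and $\sin^2s$.

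Lemma 1 and the first inequality in Eq. (4) hold along this path. The hard-core Hamiltonian thus has inverse gap and interaction strength bounded by powers of $L^{\gamma'}$.

Quasi-adiabatic continuation [15] transports the doublet to the fine grid. It maps an operator $A$ of radius at most $L^{\gamma'}$ to an operator $A'$ of radius $r'=L^{p\gamma'}$, up to $\|A\|e^{-L^{\gamma'}}$. Choose $\gamma'$ so that $r'$ and $L^{\gamma'}$ are at most $L^{1/10}$. The support $X$ of $A'$ then has $O(L^{2/5})$ sites.

On the fine grid, sampling is isometric up to $\exp(-cL^{2\gamma'})$, even on $N_0$ particles. We may therefore use the continuum doublet. Each $b_x$ then annihilates an exponentially localized LLL mode and is bounded on zero modes. Expand

$$A'=\sum_{I,J\subset X}A'_{IJ}\;b_I^\dagger:\!e^{-N_X}\!:b_J,\qquad|A'_{IJ}|\le\|A\|.$$

Translate all modes magnetically by $\xi$ along either axis. The resulting matrix $A'(\xi)$ on the doublet is analytic for $|\operatorname{Im}\xi|\le1/r'$. Termwise estimation bounds it there by $\|A\|e^{O(|X|)}$.

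Translations by one side length divided by $N_\phi$ preserve the doublet. The two such translations anticommute at $N=N_0$ [11], so they act as Pauli matrices. Every traceless Pauli component of $A'(\xi)$ is therefore antiperiodic in at least one direction, with step at most $\pi/L$.

Its Fourier frequencies have modulus at least $L$. Shifting the integration contour bounds that component by $\|A\|\exp[O(|X|)-L/r']$. Taking $\gamma<\gamma'$ proves Lemma 2.

## Appendix C: Proof of Lemma 6

**Part (a).** Put $\sigma^2=\omega(D^\dagger D)$. Define two maps from the doublet tensored with $\mathbb C^2$ into Fock space:

$$T(\psi,\psi')=\sigma\psi+D\psi',\qquad T'(\psi,\psi')=D\psi-\sigma\psi'.$$

Let $O$ be a number-conserving operator of norm one, supported outside radius $r+s$. By (L4) and Lemma 2, both $T^\dagger OT$ and $T'^\dagger OT'$ equal $\sigma^2POP\otimes1$ up to

$$Cr^2\|D\|^2\big(e^{-s/C}+e^{-L^\gamma}\big).$$

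Purify the four-dimensional input with a reference system. The two output vectors have reduced states on the exterior and the reference that agree to this accuracy in trace norm. Uhlmann's theorem [17] supplies a unitary $Y$ inside radius $r+s$ with $YT\approx T'$. The error is the square root of the preceding bound.

Thus $\sigma YP\approx DP$ and $\sigma Y^\dagger P\approx-DP$. Take $K=\sigma(Y-Y^\dagger)/2$ and average over global phase rotations to make it number-conserving.

**Part (b).** Truncate $A$ at radius $r=C\ell\log^p(C\ell/\eta)$. The tail already has the required size. Multiplying the head by the hard-core projector of its support gives a bounded $D$ with $\|DP\|\le2\eta$.

Apply part (a) to $-i(D-\omega(D))$, multiply by $i$, and restore $\omega(D)$. This gives a Hermitian approximation of norm $O(\eta)$, supported in radius $2r$.

Repeat for the residual at radii $2^kr$. The successive corrections are exponentially small in their radii, so their sum is $(C\eta,Cr)$-local. Stop at radius $L^\gamma$.

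The remaining map $\Delta=\Delta P$ has norm at most $e^{-L^\gamma/C}$, and $P\Delta$ is Hermitian. Add the global Hermitian operator $\Delta+\Delta^\dagger-P\Delta$. It has the required locality because the torus has diameter $O(L^3)$ and $3\theta<\gamma$. The resulting operator satisfies $A'P=AP$ exactly.
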